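\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Rigidity beyond structural stability]{Local rigidity beyond structural stability: $C^1$ perturbations of partially hyperbolic actions on tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\rho$ be an action of $\Z^k$ by automorphisms of a torus which has no rank one factors. We prove that every smooth action $C^1$ close to $\rho$ is smoothly conjugate to $\rho$. For actions without hyperbolic elements, Damjanovi\'c and Katok obtained this conclusion for perturbations that are small together with a large number of derivatives.

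We do not assume an invariant volume, irreducibility or semisimplicity, and the center may have any dimension. The proof does not use the KAM method.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Local rigidity and hyperbolicity}
An ergodic automorphism of a torus is never smoothly rigid, since a perturbation can change the eigenvalues at a fixed point. Commuting automorphisms behave differently. We say that an action $\rho$ of $\Z^k$ by automorphisms of $\T^n$ has \emph{no rank one factors} if $\Z^k$ contains a copy of $\Z^2$ whose nonzero elements all act ergodically. By \cite{St} this is equivalent to the absence of virtually cyclic algebraic factors.

If such an action has a hyperbolic element, then every smooth action $C^1$ close to it is smoothly conjugate to it \cite{KL,KS,EF}. Closeness can even be replaced by the existence of an Anosov element \cite{FKS,RHW}. These proofs start from a topological conjugacy, which hyperbolicity provides, and show that it is smooth.

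Many actions without rank one factors have no hyperbolic element. For an example on $\T^6$, take a quadratic extension of a totally real cubic field with exactly four real embeddings. The units of relative norm one contain a copy of $\Z^2$, and they all have modulus one at the complex place. For perturbations of such actions there is no conjugacy to start from. Three methods have been used for partially hyperbolic actions.

\begin{enumerate}
\item The KAM method. Damjanovi\'c and Katok \cite{DK1} proved that every toral action without rank one factors is rigid under perturbations that are small in $C^l$, where $l$ is large and depends on the action.
\item The geometric method \cite{DK2,VW}. It applies to homogeneous actions whose Lyapunov foliations generate the center directions. On the torus these foliations commute and generate nothing new.
\item The study of accessibility classes when the center has dimension two, begun by Rodriguez Hertz \cite{RH}. In that setting Sandfeldt \cite{Sa} proved rigidity of large centralizers for volume preserving $C^1$ perturbations of certain irreducible automorphisms.
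\end{enumerate}

It is natural to ask whether $l=1$ suffices in \cite{DK1}, as it does in the hyperbolic case. To our knowledge this has remained open. We show that it does.

Our starting point is the method of Kalinin and Katok \cite{KK}. They use a semiconjugacy to the linear model to control how returns along a wall of a Weyl chamber act on the corresponding Lyapunov leaves. Ergodicity along the wall then makes these leaves homogeneous. We observe that part of the semiconjugacy survives without hyperbolicity, and that this part is enough to run their scheme. Two new difficulties appear. The exponents come in opposite pairs, so the proof of ergodicity in \cite[Section 3.3]{KK} does not apply. Moreover, the partial semiconjugacy says nothing about the center direction.

\subsection{Formulation of results}
Throughout, $\rho$ has no rank one factors and $\al$ is an action of $\Z^k$ by $C^\infty$ diffeomorphisms of $\T^n$. Closeness of actions is measured on a fixed set of generators.

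\begin{theorem}\label{main}
If $\al$ is sufficiently $C^1$ close to $\rho$, then $\al$ is conjugate to $\rho$ by a $C^\infty$ diffeomorphism homotopic to the identity.
\end{theorem}

\begin{corollary}
Every such $\al$ preserves a smooth volume, and its Lyapunov exponents for every invariant measure are those of $\rho$.
\end{corollary}

Let $E^0\subset\R^n$ be the Lyapunov subspace of $\rho$ with zero exponent. For a class $\la$ of positively proportional nonzero exponents, let $E^\la$ be the sum of their Lyapunov subspaces, and put $E=\bigoplus_\la E^\la$. Superscripts on a vector denote its components in such splittings.

If $\rho(g)$ is ergodic, then $1$ is not one of its eigenvalues, so $\al(g)$ has a unique fixed point near $0$. By commutativity the whole action fixes this point. After conjugating by a small translation we may assume that it is $0$. We lift $\al$ to an action on $\R^n$ fixing $0$ and keep the same notation. The next lemma is what remains of Franks' semiconjugacy; compare \cite[Lemma 1.2]{KK}.

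\begin{lemma}\label{franks}
There is a continuous map $h:\R^n\to E$ such that $h(x)-x^E$ is $\Z^n$-periodic, $h(0)=0$, and $h\circ\al(g)=\rho(g)\circ h$ for all $g$.
\end{lemma}

\begin{proof}
Fix $\la$ and an element $s$ such that $\rho(s)$ expands $E^\la$. Consider the continuous maps $u:\R^n\to E^\la$ for which $u(x)-x^\la$ is periodic. On this space some power of the operator $u\mapsto\rho(-s)\circ u\circ\al(s)$ is a contraction. Let $h^\la$ be its unique fixed point. For every $g$ the map $\rho(-g)\circ h^\la\circ\al(g)$ is also a fixed point, so it equals $h^\la$. Put $h=\sum h^\la$.
\end{proof}

In Section~\ref{prelim} we lift the translations by $v\in E^\la$ through $h$ to homeomorphisms $\Phi_v$ of $\R^n$ that commute with $\Z^n$. We call these actions of the groups $E^\la$ the \emph{Lyapunov flows}. Two of them commute unless their classes are opposite. The main technical result deals with opposite classes.

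\begin{theorem}\label{commute}
If $\al$ is sufficiently $C^1$ close to $\rho$, there is a nonempty closed set $Y\subset\R^n$, invariant under $\Z^n$, $\al$ and the Lyapunov flows, on which all the Lyapunov flows commute.
\end{theorem}

The second step turns commutativity into a conjugacy.

\begin{theorem}\label{partial}
Let $r\ge2$. If $\al$ is sufficiently $C^1$ close to $\rho$, then $Y=\R^n$, and there is a homeomorphism $H$ of $\T^n$, homotopic to the identity, with $H\circ\al=\rho\circ H$. Along each subspace $E^0\oplus E^\la$ the map $H^{-1}$ has bounded derivatives up to order $r-1$, and its first derivative is uniformly injective.
\end{theorem}

\begin{remark}
Several ideas besides those of \cite{KK} are borrowed. Einsiedler and Lindenstrauss \cite{EL} combined entropy with Diophantine estimates to handle opposite exponents in linear measure rigidity, and Section~\ref{walls} is in that spirit. The Gleason--Palais theorem was applied to groups generated by Lyapunov flows in \cite{VW,SV}. The holonomy action of $\Z^n$ on a center leaf, and its slow growth, appear in \cite{RH}. Constructing a conjugacy by averaging goes back to Herman \cite{He}.
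\end{remark}

\section{Weyl chambers, invariant foliations, and Lyapunov flows}\label{prelim}

\subsection{Preliminaries}
The kernels in $\R^k$ of the nonzero exponents of $\rho$ are the \emph{walls}. The components of the complement of their union are the \emph{Weyl chambers}. We write $-\la$ for the class opposite to $\la$, with $E^{-\la}=0$ if there is none.

For each wall $\ker\la$ fix a point $t$ that lies on this wall and on no other. Let $F^+$ and $F^-$ be the sums of the Lyapunov subspaces whose exponents are positive and negative at $t$, respectively. Then
\[
\R^n=F^-\oplus Z\oplus F^+,\qquad Z=E^0\oplus E^\la\oplus E^{-\la}.
\]
The two chambers adjacent to $t$ have unstable subspaces $F^+\oplus E^\la$ and $F^+\oplus E^{-\la}$.

\begin{lemma}\label{dioph}
There are $A,C>0$ with the following property. Let $\delta$ be small, $R\ge\delta^{-A}$ and $\xi\in\T^n$. For every ball of radius $\delta$ in $\T^n$, the proportion of vectors $v\in F^+$ with $|v|\le R$ for which $\xi+v$ lies in that ball is between $C^{-1}\delta^n$ and $C\delta^n$.
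\end{lemma}

\begin{proof}
The smallest rational subspace $V$ containing $F^+$ is $\rho$-invariant. The exponents on $\R^n/V$ are nonpositive at $t$ and sum to zero. Hence they all vanish at $t$ and are multiples of one functional. This functional takes arbitrarily small values on nonzero elements of the ergodic subgroup $\Z^2$. By Kronecker's theorem, one of these elements has only roots of unity as eigenvalues on $\R^n/V$. Therefore $V=\R^n$.

Since $F^+$ has a basis with algebraic entries, Liouville's inequality shows that a nonzero integer functional $m$ has norm at least $C^{-1}|m|^{-A_0}$ on $F^+$, for some $A_0$. The average of the corresponding character over the ball of radius $R$ in $F^+$ is thus $O(|m|^{A_0}/R)$. Apply this to the Fourier series of smooth bump functions above and below the indicator function of the given ball.
\end{proof}

After increasing $A$ we obtain the following consequence.
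\smallskip

$(\mathcal D)$ \emph{For every $\xi$ in the unit ball of $Z$ and every small $\delta$ there is $m\in\Z^n$ with $|m|\le\delta^{-A}$ and $|m^Z-\xi|\le\delta$.}

\subsection{Invariant foliations}\label{foliations}
We consider elements $s\in\Z^k$ together with invariant splittings $\R^n=E^-\oplus E^c\oplus E^+$ on which the exponents of $\rho(s)$ lie in $(-\infty,-\kappa)$, $(-\eta,\eta)$ and $(\kappa,\infty)$, where $0<\eta<\kappa$. Two cases are needed.

\begin{itemize}
\item[(a)] The element $s$ belongs to a fixed finite set $\Sigma=-\Sigma$ containing one element of each Weyl chamber, and $E^c=E^0$. Here $\kappa$ is fixed and $\eta$ can be arbitrarily small.
\item[(b)] The splitting is $F^-\oplus Z\oplus F^+$ for some wall, and $s$ is a lattice point nearest to a large multiple of $t$. Here $\kappa/\eta$ can be arbitrarily large.
\end{itemize}

Put $f=\al(s)$ and $S=\rho(s)$. We use the following standard facts, valid when $\al$ is sufficiently $C^1$ close to $\rho$; see \cite{HPS,PSW}, and \cite{W} for the $C^r$ statements.

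There are $f$-invariant, $\Z^n$-periodic foliations $W^\pm$, $W^{c\pm}$ and $W^c=W^{c+}\cap W^{c-}$ of $\R^n$. Their leaves are graphs of uniformly bounded slope over $E^\pm$, $E^c\oplus E^\pm$ and $E^c$. For $j\ge0$,
\begin{align}
|f^{\mp j}x-f^{\mp j}y|&\le Ce^{-\kappa j}|x-y| &&\text{if } y\in W^\pm(x),\label{strong}\\
|f^{\pm j}x-f^{\pm j}y|&\le Ce^{\eta j}|x-y| &&\text{if } y\in W^{c\mp}(x).\label{weak}
\end{align}
Conversely, $y\in W^\pm(x)$ if the left side of \eqref{strong} is $O(e^{-\eta j})$, and $y\in W^{c\mp}(x)$ if the left side of \eqref{weak} is $O(e^{\kappa j})$. Finally, if $\kappa/\eta$ is large in terms of $r$, the leaves of $W^c$ are uniformly $C^r$, and so are the holonomies along $W^\pm$ between leaves of $W^c$ at bounded distance. This last statement depends only on the rates in \eqref{strong} and \eqref{weak}.

Let $h^\pm$ be the components of $h$ in $E^\pm$. If $y\in W^{c-}(x)$, then $S^j(h^+y-h^+x)=O(e^{\eta j})$, so $h^+y=h^+x$. Conversely, if $h^+y=h^+x$, the $E^+$-component of $f^jy-f^jx$ stays bounded. The other components are $O(e^{\eta j})$ because $f-S$ is bounded. Thus \emph{the leaves of $W^{c\mp}$ are the level sets of $h^\pm$}. In case (a) the leaves of $W^c$ are the level sets of $h$ and do not depend on $s$. We call them \emph{center leaves}.

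\subsection{Lyapunov flows}

\begin{lemma}\label{flows}
There are continuous actions $v\mapsto\Phi_v$ of the groups $E^\la$ on $\R^n$, commuting with $\Z^n$, with the following properties.
\begin{itemize}
\item[(i)] $h(\Phi_vx)=h(x)+v$ and $\al(g)\circ\Phi_v=\Phi_{\rho(g)v}\circ\al(g)$.
\item[(ii)] The actions of $E^\la$ and $E^{\la'}$ commute unless $\la'=-\la$. In cases (a) and (b) they therefore combine to an action of $E^+$ and an action of $E^-$, and $\Phi_vx\in W^\pm(x)$ for $v\in E^\pm$.
\item[(iii)] There is $\theta>0$, depending only on $\rho$, such that $|\Phi_vx-x|\le C|v|^\theta$ for $|v|\le1$. In case (a), for $v$ in a bounded subset of $E^+$,
\[
|\Phi_vx-\Phi_vy|\le C|x-y|^\theta\quad\text{if } y\in W^{c-}(x),\ |x-y|\le1.
\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $s\in\Sigma$. On a leaf of $W^+$ the map $h^-$ is constant. The map $h^+$ is injective there, since \eqref{strong} and \eqref{weak} give $W^+(x)\cap W^{c-}(x)=\{x\}$. In the graph coordinate $h^+$ is at bounded distance from the identity, so it maps the leaf homeomorphically onto $E^+$.

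For $v\in E^+$ let $\Phi^s_vx$ be the point of $W^+(x)$ at which $h$ equals $h(x)+v$. This defines a continuous action of $E^+$. The maps $\al(g)$ are bi-Lipschitz and commute with $f$, so they preserve $W^+$. Hence $\Phi^s$ satisfies (i).

Let $\Lambda=2\max_{s\in\Sigma}\|\rho(s)\|$, which bounds the Lipschitz constants of $f^{\pm1}$. For $0<|v|\le1$ take the largest $j$ with $\Lambda^j|v|\le1$. Then $|f^j\Phi^s_vx-f^jx|\le C$, and \eqref{strong} gives the first estimate in (iii). For the second, iterate backward $j$ times and then forward using \eqref{weak}:
\[
|\Phi^s_vx-\Phi^s_vy|\le Ce^{\eta j}\bigl(\Lambda^j|x-y|+e^{-\kappa j}\bigr).
\]
Choose $j$ so that the two terms in parentheses are comparable. As long as $\eta\le\kappa/2$, the resulting exponent is bounded below in terms of $\rho$.

Now let $s'$ be any element as in (a) or (b) whose space $E^+$ also contains $v$, and let $\kappa',\eta'$ be its rates. By (i) and (iii),
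\[
|\al(-js')\Phi^s_vx-\al(-js')x|\le Ce^{-\theta\kappa' j}.
\]
We may assume $\eta'<\theta\kappa'$, so $\Phi^s_vx$ lies on the leaf of $W^+$ for $s'$ through $x$. In particular $\Phi_v=\Phi^s_v$ does not depend on $s\in\Sigma$. Two classes that are not opposite are both positive on some chamber, and (ii) follows.
\end{proof}

We use the projection to $E^c$ as a coordinate on each leaf of $W^c$.

\begin{lemma}\label{growth}
Let $r$ and $\e>0$ be given. If $\eta/\kappa$ is small enough, then in cases (a) and (b), for $v\in E^\pm$, the map $\Phi_v$ sends leaves of $W^c$ to leaves of $W^c$. Its derivatives of orders $1,\dots,r$ along these leaves are bounded by $C(1+|v|)^\e$, and
\[
|(\Phi_vx-x)^c|\le C(1+|v|)^\e.
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{flows}, $\Phi_v$ is a holonomy along $W^\pm$ between leaves of $W^c$. This settles the case of bounded $v$. For large $v\in E^+$ write
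\[
\Phi_v=f^j\circ\Phi_{S^{-j}v}\circ f^{-j},\qquad j=\lceil\kappa^{-1}\log|v|\rceil,
\]
so that $S^{-j}v$ is bounded. By \eqref{weak} and the chain rule, the derivatives of this composition along $W^c$ up to order $r$ are $O(e^{K\eta j})$, where $K$ depends only on $r$. Since $f-S$ is bounded, two points at bounded distance have images under $f^j$ whose $E^c$-components differ by $O(e^{\eta j})$. The case $v\in E^-$ is symmetric.
\end{proof}

\noindent\textbf{Choice of constants.} The exponents $A$ and $\theta$ depend only on $\rho$. Given $r$, we take $\e$ small in terms of $\rho$ and $r$. We then choose the elements in (b), and finally the $C^1$ neighborhood of $\rho$, so that Lemma~\ref{growth} holds and $\eta\le\e$ in case (a). The symbol $\e'$ denotes a positive number, changing from line to line, which is at most $\e$ times a constant depending only on $\rho$ and $r$. Multiplicative constants $C$ may depend on $\al$. Thus the higher derivatives of $\al$ affect the constants $C$ but never the exponents.

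\section{Proof of Theorem~\ref{commute}}

Let $Y$ be the preimage in $\R^n$ of a minimal nonempty closed subset of $\T^n$ invariant under $\al$ and the Lyapunov flows. In Sections~\ref{walls} and \ref{lie} we fix a wall for which both $\la$ and $-\la$ occur, and we write $F=F^+$. The action $\Phi(F)$ commutes with both $\Phi(E^\la)$ and $\Phi(E^{-\la})$. It plays the role of the returns along the wall in \cite{KK}. Only the foliations of case (a) are used in this section.

\subsection{Ergodicity along walls}\label{walls}

\begin{proposition}\label{ergodic}
Let $\mu$ be a probability measure on $\T^n$ invariant under $\al$ and $\Phi(F)$. Then almost every ergodic component of $\mu$ for $\Phi(F)$ is invariant under $\Phi(E^\la)$ and $\Phi(E^{-\la})$.
\end{proposition}

By symmetry it is enough to treat $E^\la$. Take $s\in\Sigma$ with $E^+=F\oplus E^\la$, and put $e^\sigma=|\det S|_{E^+}|$. Choose a ball $B\subset E^+$ centered at $0$, of radius at least one, and a bounded set $D\subset W^{c-}(0)$ such that $Q=\Phi(B)D$ contains the unit cube. Each $x\in Q$ is uniquely of the form $\Phi_vz$ with $z\in D$, and then $v=h^+(x)$.

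\begin{lemma}\label{frostman}
Let $\nu$ be any $\Phi(F)$-invariant probability measure, $v\in E^+$ and $N$ large. The projection to $\T^n$ of
\[
Q'=\{x\in Q: h^+(x)\in v+S^{-N}B\}
\]
has measure at most $Ce^{(-\sigma+\e')N}$, where $C$ does not depend on $\nu$, $v$ or $N$.
\end{lemma}

\begin{proof}
Put $\delta=\Lambda^{-N}$ and $R=\delta^{-A}$. Fix $x$, and suppose that $\Phi_ax\in Q'+m$ with $a\in F$, $|a|\le R$ and $m\in\Z^n$. Consider the point $h(x)+x^0+a-m$. Its $E^+$-component lies in $v+S^{-N}B$, its $E^-$-component is bounded, and its $E^0$-component is $O(R^\e)$ by Lemma~\ref{growth}.

These conditions define a convex set of volume at most $Ce^{(-\sigma+\e')N}$ that contains a ball of radius $\delta$. It is covered by $C\delta^{-n}e^{(-\sigma+\e')N}$ balls of radius $\delta$. By Lemma~\ref{dioph}, the proportion of such $a$ is at most $Ce^{(-\sigma+\e')N}$. Integrate over $x$ and use the invariance of $\nu$.
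\end{proof}

\begin{proof}[Proof of Proposition~\ref{ergodic}]
Let $\nu_x$ be the weak limit of the averages of $\delta_{\Phi_ax}$ over large balls in $F$, where it exists. Almost everywhere this is the ergodic component of $x$, and $\nu_{fx}=f_*\nu_x$. Since $\Phi(E^+)$ is abelian, $\nu_{\Phi_vx}=(\Phi_v)_*\nu_x$ for \emph{every} $v\in E^+$ whenever $\nu_x$ exists.

Let $L_x\subset E^+$ be the stabilizer of $\nu_x$. It is a closed subgroup, it depends measurably on $x$, and $L_{fx}=SL_x$ almost everywhere. It is almost surely a linear subspace. Indeed, otherwise the distance from its identity component to its other components would be positive and would tend to zero under $f^{-j}$, contradicting Poincar\'e recurrence.

Suppose that $L_x\ne E^+$ on a set of positive measure. This set is invariant under $f$ and $\Phi(F)$, and we restrict $\mu$ to it and normalize. We will cover half of some component by too few sets of the kind in Lemma~\ref{frostman}.

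The ellipsoid $S^T(2B)$ has volume proportional to $e^{\sigma T}$, and its semiaxes are at least $C^{-1}e^{\kappa T}$. So there is $C_0$, independent of $T$, such that the ellipsoid is covered by $C_0e^{\sigma T}$ translates of $B$, and its intersection with the $1$-neighborhood of any hyperplane is covered by $C_0e^{(\sigma-\kappa)T}$ translates. Fix an integer $T$ with $2C_0\le e^{\kappa T/4}$.

By Luzin's theorem there is a compact set $K$ with $\mu(K)>3/4$ on which $\nu_x$ and the proper subspace $L_x$ are continuous. There is $\delta>0$ such that, for $x,y\in K$ and $w\in S^T(2B)$,
\begin{equation}\label{slab}
\nu_x=\nu_y\ \text{ and }\ \dist(y,\Phi_wx)\le\delta\quad\Longrightarrow\quad\dist(w,L_x)\le1.
\end{equation}
This follows by compactness, because $y=\Phi_wx$ and $\nu_x=\nu_y$ imply $w\in L_x$.

Let $N=MT$ with $M$ large. Call $y$ \emph{good} if $f^{iT}y\in K$ for at least half of the indices $i=1,\dots,M$. By Markov's inequality the good points have measure greater than $1/2$. Hence there is a component $\nu$ and a set $X$ of good points with $\nu(X)>1/2$, such that $\nu_{f^jy}=f^j_*\nu$ for all $y\in X$ and $j\ge0$. Lift the points of $X$ to $Q$.

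Divide $D$ into at most $Ce^{\e'N}$ pieces of diameter at most $e^{-2\eta N/\theta}$. Sort the points $y=\Phi_vz$ of $X$ according to the piece containing $z$ and the set $I$ of indices $i$ with $f^{iT}y\in K$. This gives at most $C2^Me^{\e'N}$ classes. If $y=\Phi_vz$ and $y'=\Phi_{v'}z'$ are in one class, Lemma~\ref{flows}(iii) and \eqref{weak} give, for large $M$,
\begin{equation}\label{track}
|f^jy'-\Phi_{S^j(v'-v)}f^jy|\le Ce^{-\eta N}\le\delta,\qquad 0\le j\le N.
\end{equation}

We cover the values of $v$ in one class by translates of $S^{-iT}B$, by induction on $i$. Consider the points of the class for which $v$ lies in a given translate of $S^{-(i-1)T}B$, and fix one of them, $y$. For any other such point, $w=S^{iT}(v'-v)$ lies in $S^T(2B)$. If $i\in I$, then \eqref{slab} and \eqref{track} also place $w$ within distance $1$ of the proper subspace $L_{f^{iT}y}$. Thus the number of translates is multiplied by at most $C_0e^{(\sigma-\kappa)T}$ if $i\in I$, and by at most $C_0e^{\sigma T}$ otherwise.

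Since $|I|\ge M/2$, we end with at most $C_0^Me^{(\sigma-\kappa/2)N}$ translates of $S^{-N}B$. Lemma~\ref{frostman} now gives
\[
\tfrac12\le C(2C_0)^Me^{(-\kappa/2+\e')N}\le Ce^{(-\kappa/4+\e')N}.
\]
For small $\e$ and large $N$ this is false.
\end{proof}

\subsection{The group generated by two opposite flows}\label{lie}
Let $\mathcal G$ be the group generated by $\Phi(E^\la)$ and $\Phi(E^{-\la})$. We use the following theorem of Gleason and Palais \cite[Section 7]{GP}.
\smallskip

\emph{An arcwise connected topological group that admits a continuous injective map into $\R^n$ is a connected Lie group for a finer topology with the same continuous paths.}
\smallskip

\noindent The finer topology is generated by the arc components of open sets. The dimension of the Lie group is at most $n$, by invariance of domain.

\begin{lemma}\label{twostep}
The restriction of $\mathcal G$ to $Y$ is nilpotent of class at most two.
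\end{lemma}

\begin{proof}
The group $\Z^k\ltimes F$ is solvable, so it preserves a probability measure $\mu$ on $Y/\Z^n$. Let $\nu$ be a typical ergodic component for $\Phi(F)$, and let $Y_\nu\subset\R^n$ be the preimage of $\supp\nu$. By Proposition~\ref{ergodic}, $\mathcal G$ preserves $Y_\nu$. Let $G_\nu$ be the restriction of $\mathcal G$ to $Y_\nu$, with the uniform topology. It is an arcwise connected topological group.

By ergodicity there is a point $x$ for which $\Phi(F)x+\Z^n$ is dense in $Y_\nu$. Elements of $G_\nu$ commute with $\Phi(F)$ and $\Z^n$, so they are determined by their values at $x$. Hence $G_\nu$ is a Lie group of dimension at most $n$. The two flows are continuous homomorphisms into $G_\nu$ and generate it. So its Lie algebra is generated by the images of $E^\la$ and $E^{-\la}$.

Let $\mathfrak f$ be the span of the brackets of lengths two and three in the free Lie algebra on $E^\la\oplus E^{-\la}$. It is a finite dimensional representation of $\Z^k$, which we again denote by $\rho$. For $P\in\mathfrak f$ let $\exp_\nu P\in G_\nu$ be the exponential of the image of $P$, and put
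\[
D_\nu(P)=\sup_{x\in Y_\nu}|(\exp_\nu P)x-x|.
\]
The map $w\mapsto h(wx)-h(x)$ is a continuous homomorphism from $G_\nu$ to the abelian group $E$. It vanishes on $\exp_\nu P$, so $\exp_\nu P$ preserves every center leaf.

By the commutator construction in the proof of the ball-box theorem \cite[Chapter 2]{Mo}, an element of $G_\nu$ at small distance $u$ from the identity is a product of boundedly many elements $\Phi_v$ with $|v|=O(u^{1/n})$. Lemma~\ref{flows}(iii) then shows that
\[
C_\nu=\sup_{0<\|P\|\le1}\frac{D_\nu(P)}{\|P\|^{\theta/n}}<\infty.
\]
The function $C_\nu$ is measurable in $\nu$. Indeed, $D_\nu(P)$ is continuous in $P$. Also, the Lie product and commutator formulas express $\exp_\nu P$ as an iterated limit of words that do not depend on $\nu$, and the maximal displacement of a fixed word on $Y_\nu$ is lower semicontinuous in $\nu$.

Let $P$ lie in a Lyapunov subspace of $\mathfrak f$ with nonzero exponent. This exponent is proportional to those in $\la$, so there is $s\in\Sigma$ with $\|S^jP\|\le Ce^{-\beta j}$, where $\beta>0$ depends only on $\rho$. Conjugation by $f^j$ is a Lie isomorphism from $G_\nu$ to $G_{f^j_*\nu}$, and it takes $\exp_\nu P$ to $\exp_{f^j_*\nu}S^jP$. By \eqref{weak}, for large $j$,
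\[
D_\nu(P)\le Ce^{\eta j}D_{f^j_*\nu}(S^jP)\le C\,C_{f^j_*\nu}\,e^{(\eta-\beta\theta/n)j}.
\]
We may assume $\eta<\beta\theta/n$. For almost every $\nu$, Poincar\'e recurrence gives a sequence of $j$ along which $C_{f^j_*\nu}$ is bounded. Hence $D_\nu(P)=0$. The same holds for all multiples of $P$, so the image of $P$ in the Lie algebra is zero.

Now take $a,b,v$ in Lyapunov subspaces of $E^\la\oplus E^{-\la}$. If the exponent of $[a,b]$ is nonzero, then $[a,b]$ has zero image. Otherwise the exponent of $[v,[a,b]]$ is nonzero, and this bracket has zero image. Thus $G_\nu$ is nilpotent of class at most two.

Finally, consider the set of points of $Y$ fixed by the normal subgroup $[\mathcal G,[\mathcal G,\mathcal G]]$. It is closed and contains $Y_\nu$. It is invariant under $\mathcal G$ and $\al$, which normalize this subgroup, and under $\Z^n$ and the other flows, which commute with it. By minimality it is all of $Y$.
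\end{proof}

\subsection{Conclusion of the proof}
It remains to show that the central commutators are trivial. They preserve center leaves, so we may assume that $c=\dim E^0$ is positive.

Define the \emph{length} of a word $\Phi_{v_1}\cdots\Phi_{v_l}$ in the Lyapunov flows to be $\sum|v_i|$. By Lemmas~\ref{flows} and \ref{twostep}, on $Y$ the commutators $[\Phi_a,\Phi_b]$ with $a\in E^\la$, $b\in E^{-\la}$ commute with all the flows. They are therefore biadditive in $(a,b)$, as well as continuous. Choose bases $a_i$ and $b_j$ for each pair of opposite subspaces. Then a word $w$ of length at most $R\ge2$ agrees on $Y$ with a product
\[
\prod\Phi_{v_\la}\prod[\Phi_{t_{ij}a_i},\Phi_{b_j}],\qquad |v_\la|\le R,\quad |t_{ij}|\le CR^2.
\]
The number of factors depends only on $\rho$. By Lemma~\ref{growth}, if $x,y\in Y$ lie on one center leaf, then
\begin{equation}\label{words}
|wx-wy|\le CR^{\e'}|x-y|,\qquad |(wx-x)^0|\le CR^{\e'}.
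\end{equation}

\begin{lemma}\label{drift}
Let $\gamma x=w(x+m)$, where $m\in\Z^n$ and $w$ has length at most $R$, and suppose that $\gamma$ preserves $h$. If $x\in Y$ and $|\gamma x-x|\le\delta\le1$, then $|m^0|\le C\delta(R/\delta)^{\e'}$.
\end{lemma}

\begin{proof}
We have $\gamma^ix=w^i(x+im)$, and $x$ and $\gamma x$ lie on one center leaf. By \eqref{words},
\[
|\gamma^jx-x|\le Cj\delta(jR)^{\e'},\qquad |(\gamma^jx-x)^0-jm^0|\le C(jR)^{\e'}.
\]
Take $j=\lceil1/\delta\rceil$.
\end{proof}

Suppose that $[\Phi_a,\Phi_b]x\ne x$ for some $x\in Y$. Then
\[
J=\{[\Phi_{ua},\Phi_b]x:0\le u\le1\}
\]
is a nonconstant path in $Y$ lying on the center leaf of $x$. Let $\delta$ be small. By $(\mathcal D)$ there are at least $C^{-1}\delta^{-c}$ vectors $m\in\Z^n$ with $|m|\le\delta^{-A}$ whose components $m^0$ are bounded and $\delta$-separated. For each of them put
\[
\gamma_my=\Bigl(\prod_\la\Phi_{-m^\la}\Bigr)(y+m),
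\]
with the factors in a fixed order. This map preserves $h$.

By \eqref{words}, the paths $\gamma_mJ$ lie in the ball of radius $\delta^{-\e'}$ about $x$ in its center leaf, and each has diameter at least $\delta^{\e'}$. A point of $\gamma_{m'}J$ is taken to any given point of $\gamma_mJ$ by a map as in Lemma~\ref{drift}, with lattice vector $m-m'$ and $R\le C\delta^{-A}$. Since $|m^0-m'^0|\ge\delta$, distinct paths are at distance at least $\delta^{1+\e'}$.

Project the paths to $E^0$. They have disjoint neighborhoods of radius $\delta^{1+\e'}$, each of volume at least $\delta^{c-1+\e'}$. Comparing with the volume of the ball gives $\delta^{-1+\e'}\le\delta^{-\e'}$. This is false for small $\e$ and $\delta$, and Theorem~\ref{commute} is proved. \qed

\section{Proof of Theorems~\ref{partial} and \ref{main}}

Fix any wall. In this section $W^c$ is the foliation of case (b), whose leaves are graphs over $Z$. Put $d=\dim Z$ and $F'=F^+\oplus F^-$, and let a prime denote the $F'$-component. For $v\in F'$ write $\Phi_v=\Phi_{v^+}\Phi_{v^-}$.

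Let $L$ be a leaf of $W^c$, identified with $Z\cong\R^d$ by projection. It is a level set of $h'$, so it is preserved by the maps
\[
T_my=\Phi_{-m'}(y+m),\qquad m\in\Z^n.
\]
By Lemma~\ref{growth},
\begin{equation}\label{T}
\max_{1\le i\le r}\|D^iT_m\|\le C(1+|m|)^{\e'},\qquad |T_my-y-m^Z|\le C(1+|m|)^{\e'}.
\end{equation}
By Theorem~\ref{commute}, the maps $T_m$ form an action of $\Z^n$ on $L\cap Y$.

\subsection{Density of holonomy orbits}

\begin{lemma}\label{dense}
There is $A_1\ge1$, depending only on $\rho$, such that the following holds for every $x\in L\cap Y$ and all large $J$. Each point of $L$ within distance $J/2$ of $x$ lies within $J^{-1/(2d)}$ of some point $T_mx$ with $|m|\le J^{A_1}$.
\end{lemma}

\begin{proof}
Let $e_1,\dots,e_d$ be an orthonormal basis of $Z$. By $(\mathcal D)$ choose $m_i\in\Z^n$ with $|m_i|\le J^{2A}$ and $|m_i^Z-e_i/J|\le J^{-2}$. By \eqref{T}, the points $T_{jm_i}x$ with $0\le j\le J$ lie in a ball of radius $J^{\e'}$. Two of them are therefore within $J^{-1/d+\e'}$ of each other. Moving one of the two back to $x$, we find $1\le j_i\le J$ such that $n_i=j_im_i$ satisfies
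\[
|T_{n_i}x-x|\le J^{-1/d+\e'}.
\]

For $l\in\Z^d$ in the box $|l_i|\le J^2/j_i$, put $\varphi(l)=T_{\sum l_in_i}x$. The lattice vectors that occur have norm at most $J^{2A+3}$. By the group law and \eqref{T}, adjacent vertices of the box have images within $J^{-1/d+\e'}$ of each other, and
\[
\varphi(l)=x+\sum_i\frac{l_ij_i}{J}\,e_i+O(J^{\e'}).
\]
Extend $\varphi$ piecewise linearly to the box. On the two faces where $l_i$ is extreme, the $i$th coordinate of $\varphi-x$ is $\pm J+O(J^{\e'})$. By the Poincar\'e--Miranda theorem, the image of $\varphi$ contains the ball of radius $J/2$ about $x$. Every point of the image is within $J^{-1/(2d)}$ of the image of a vertex.
\end{proof}

Apply the lemma to a leaf that meets $Y$. Since $Y$ is closed, it contains this leaf. Every point of $\R^n$ is carried to the leaf by the flows, so $Y=\R^n$. Thus the flows commute everywhere. From now on $L=W^c(0)$. The maps $T_m$ form an action of $\Z^n$ on $L$, all of whose orbits are dense.

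\subsection{Smoothness along the neutral foliation of a wall}\label{smooth}

\begin{lemma}\label{linearize}
There is a $C^{r-1}$ diffeomorphism $\psi:L\to Z$ such that $\psi(0)=0$ and $\psi\circ T_m=\psi+m^Z$ for all $m\in\Z^n$.
\end{lemma}

\begin{proof}
Let $\psi_R(y)$ be the average of $T_my-m^Z$ over $m\in\Z^n\cap[-R,R]^n$. By \eqref{T}, its derivatives of orders $1,\dots,r$ are $O(R^{\e'})$. Translating the cube by $p\in\Z^n$ with $|p|\le R^{1/2}$ changes a proportion $O(R^{-1/2})$ of its points. Since $T_my-m^Z-y=O(R^{\e'})$, we get
\begin{equation}\label{almost}
|\psi_R(T_py)-\psi_R(y)-p^Z|\le CR^{-1/2+\e'}.
\end{equation}

Put $u_R=\psi_{2R}-\psi_R$. By \eqref{almost}, $|u_R(T_p0)-u_R(0)|\le CR^{-1/2+\e'}$. Apply Lemma~\ref{dense} with $J=R^{1/(2A_1)}$, and put $\beta=1/(4dA_1)$. The points $T_p0$ with $|p|\le R^{1/2}$ are $R^{-\beta}$-dense in the ball of radius $J/2$. On that ball the Lipschitz bound for $u_R$ gives
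\[
|u_R-u_R(0)|\le CR^{-\beta+\e'}.
\]
Interpolating with the $C^r$ bound, we obtain on every fixed ball
\[
\|u_R-u_R(0)\|_{C^{r-1}}\le CR^{-\beta/r+\e'}.
\]
The exponent is negative for small $\e$. Hence $\psi_{2^i}-\psi_{2^i}(0)$ converges in $C^{r-1}$ on compact sets to a map $\psi$. By \eqref{almost}, $\psi\circ T_p=\psi+p^Z$.

Let $y\in L$, and choose $m\in\Z^n$ at bounded distance from $y$ in $\R^n$. The component $m'$ is bounded, because $h'$ vanishes on $L$. So $T_{-m}y$ lies in a fixed bounded set, and $\psi(y)-y=\psi(T_{-m}y)+m^Z-y$ is bounded. Therefore $\psi$ is proper and onto. By Sard's theorem $D\psi$ is invertible somewhere. The set where it is invertible is open and invariant under the maps $T_m$, so it is all of $L$. A proper local diffeomorphism of $\R^d$ is a diffeomorphism.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{partial}]
Every point of $\R^n$ is uniquely of the form $\Phi_vy$ with $v\in F'$ and $y\in L$. Define a homeomorphism of $\R^n$ by
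\[
H(\Phi_vy)=v+\psi(y).
\]
Since $\Phi_vy+m=\Phi_{v+m'}T_my$, we have $H(x+m)=H(x)+m$. So $H$ descends to a homeomorphism of $\T^n$ homotopic to the identity.

The map $b=H\al(g)H^{-1}$ fixes $0$. It satisfies $b(\xi+v)=b(\xi)+\rho(g)v$ for $v\in F'$ and for $v\in\Z^n$. The group $F'+\Z^n$ is dense in $\R^n$, so $b=\rho(g)$.

We have $H^{-1}(\xi)=\Phi_{\xi'}\psi^{-1}(\xi^Z)$. By Lemmas~\ref{growth} and \ref{linearize} and periodicity, $H^{-1}$ has bounded derivatives up to order $r-1$ along $Z$, and its first derivative along $Z$ is uniformly injective.

The map $H$ does not depend on the wall. Indeed, two such conjugacies differ by a homeomorphism that commutes with an ergodic automorphism. Such a homeomorphism is affine \cite{AP}. As it fixes $0$ and is homotopic to the identity, it is the identity. Each subspace $E^0\oplus E^\la$ is contained in $Z$ for the wall $\ker\la$, which completes the proof.
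\end{proof}

\subsection{Conclusion of the proof of Theorem~\ref{main}}
Apply Theorem~\ref{partial} with $r=n+3$. This fixes the $C^1$ neighborhood of $\rho$. The periodic map $H^{-1}-\mathrm{id}$ has bounded derivatives of order $r-1$ along every vector of a basis of $\R^n$. By Plancherel's formula it belongs to the Sobolev space of order $r-1$, so it is $C^1$.

The derivative of $H^{-1}$ is invertible. To see this, suppose that $D_\xi H^{-1}(v)=0$ with $v\ne0$. Choose $g$ at which the distinct Lyapunov exponents take distinct values. The conjugacy equation gives
\[
D_{\rho(jg)\xi}H^{-1}\bigl(\rho(jg)v\bigr)=0\qquad\text{for all } j.
\]
As $j\to\infty$, one Lyapunov component of $\rho(jg)v$ dominates the others. But $DH^{-1}$ is bounded, and it is uniformly injective on each Lyapunov subspace. This is a contradiction. Hence $H$ is a $C^1$ diffeomorphism.

We now increase $r$ without shrinking the neighborhood. For each wall, $H$ maps the foliations $W^\pm$, $W^{c\pm}$ and $W^c$ of case (b) to the linear ones. Since $H$ is bi-Lipschitz, \eqref{strong} and \eqref{weak} hold for these same foliations and for \emph{every} element $s$ as in (b). We can therefore make $\kappa/\eta$ as large as we like for the given action $\al$. So Lemma~\ref{growth} holds in case (b) for all $r$ and $\e$. Section~\ref{smooth} then shows that $H^{-1}$ has bounded derivatives of all orders along each subspace $Z$. By the Sobolev argument above, $H^{-1}$ is $C^\infty$. Its derivative is invertible, so $H$ is a $C^\infty$ diffeomorphism. \qed

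\begin{thebibliography}{RHW}

\bibitem[AP]{AP} R. Adler, R. Palais, \emph{Homeomorphic conjugacy of automorphisms on the torus}, Proc. Amer. Math. Soc. 16 (1965), 1222--1225.

\bibitem[DK1]{DK1} D. Damjanovi\'c, A. Katok, \emph{Local rigidity of partially hyperbolic actions I. KAM method and $\Z^k$ actions on the torus}, Ann. of Math. 172 (2010), 1805--1858.

\bibitem[DK2]{DK2} D. Damjanovi\'c, A. Katok, \emph{Local rigidity of partially hyperbolic actions II. The geometric method and restrictions of Weyl chamber flows on $SL(n,\R)/\Gamma$}, Int. Math. Res. Not. (2011), 4405--4430.

\bibitem[EF]{EF} M. Einsiedler, T. Fisher, \emph{Differentiable rigidity for hyperbolic toral actions}, Israel J. Math. 157 (2007), 347--377.

\bibitem[EL]{EL} M. Einsiedler, E. Lindenstrauss, \emph{Rigidity properties of $\Z^d$-actions on tori and solenoids}, Electron. Res. Announc. Amer. Math. Soc. 9 (2003), 99--110.

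\bibitem[FKS]{FKS} D. Fisher, B. Kalinin, R. Spatzier, \emph{Global rigidity of higher rank Anosov actions on tori and nilmanifolds}, J. Amer. Math. Soc. 26 (2013), 167--198.

\bibitem[GP]{GP} A. Gleason, R. Palais, \emph{On a class of transformation groups}, Amer. J. Math. 79 (1957), 631--648.

\bibitem[He]{He} M. Herman, \emph{Sur la conjugaison diff\'erentiable des diff\'eomorphismes du cercle \`a des rotations}, Publ. Math. IH\'ES 49 (1979), 5--233.

\bibitem[HPS]{HPS} M. Hirsch, C. Pugh, M. Shub, \emph{Invariant manifolds}, Lecture Notes in Math. 583, Springer, 1977.

\bibitem[KK]{KK} B. Kalinin, A. Katok, \emph{Measure rigidity beyond uniform hyperbolicity: invariant measures for Cartan actions on tori}, J. Mod. Dyn. 1 (2007), 123--146.

\bibitem[KL]{KL} A. Katok, J. Lewis, \emph{Local rigidity for certain groups of toral automorphisms}, Israel J. Math. 75 (1991), 203--241.

\bibitem[KS]{KS} A. Katok, R. Spatzier, \emph{Differential rigidity of Anosov actions of higher rank abelian groups and algebraic lattice actions}, Proc. Steklov Inst. Math. 216 (1997), 287--314.

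\bibitem[Mo]{Mo} R. Montgomery, \emph{A tour of subriemannian geometries, their geodesics and applications}, Amer. Math. Soc., 2002.

\bibitem[PSW]{PSW} C. Pugh, M. Shub, A. Wilkinson, \emph{H\"older foliations}, Duke Math. J. 86 (1997), 517--546.

\bibitem[RH]{RH} F. Rodriguez Hertz, \emph{Stable ergodicity of certain linear automorphisms of the torus}, Ann. of Math. 162 (2005), 65--107.

\bibitem[RHW]{RHW} F. Rodriguez Hertz, Z. Wang, \emph{Global rigidity of higher rank abelian Anosov algebraic actions}, Invent. Math. 198 (2014), 165--209.

\bibitem[Sa]{Sa} S. Sandfeldt, \emph{Centralizer classification and rigidity for some partially hyperbolic toral automorphisms}, preprint, 2023.

\bibitem[SV]{SV} R. Spatzier, K. Vinhage, \emph{Cartan actions of higher rank abelian groups and their classification}, J. Amer. Math. Soc. 37 (2024), 731--859.

\bibitem[St]{St} A. Starkov, \emph{The first cohomology group, mixing, and minimal sets of the commutative group of algebraic actions on a torus}, J. Math. Sci. 95 (1999), 2576--2582.

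\bibitem[VW]{VW} K. Vinhage, Z. J. Wang, \emph{Local rigidity of higher rank homogeneous abelian actions: a complete solution via the geometric method}, Geom. Dedicata 200 (2019), 385--439.

\bibitem[W]{W} A. Wilkinson, \emph{The cohomological equation for partially hyperbolic diffeomorphisms}, Ast\'erisque 358 (2013), 75--165.

\end{thebibliography}

\end{document}
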